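\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bT}{\mathbf T}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\br}{\mathbf r}
\newcommand{\bl}{\mathbf l}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\tP}{\widetilde P}
\newcommand{\ep}{\epsilon}
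\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Regularity threshold for the relativistic Euler equations]{The regularity threshold for rough solutions of the 3D relativistic Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the 3D relativistic Euler equations with logarithmic enthalpy and velocity in $H^s$ and modified vorticity in $H^\sigma$, where $s>\frac32$ and $s-1\le\sigma\le s$. First, we prove local well-posedness whenever $\sigma>\frac32$ and $s>\frac32+\frac2{\sigma+2}$. For $s<\frac52$, the earlier results required $\sigma\ge2$.

Second, if $\sigma\le\frac32$ or $s<\frac32+\frac2{\sigma+2}$, we construct arbitrarily small data for which no solution of the same regularity exists on any time interval. In particular, the conjectured well-posedness in $H^{2+}\times H^{2+}\times H^{\frac32+}$ is false: the exponent $2$ has to be replaced by $\frac{29}{14}$. Both results also hold for the non-relativistic isentropic Euler equations. The arc $s=\frac32+\frac2{\sigma+2}$, $\frac32<\sigma\le 2$, is not treated.
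\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper is about the least Sobolev regularity at which the Cauchy problem for the relativistic Euler equations on Minkowski space $(\R^{1+3},m)$ is well-posed. We work in the setting of Zhang \cite{Z}. The fluid has energy density $\varrho>0$, pressure $p=\varrho^\vartheta$ with $\vartheta>1$, and a future-directed velocity $\bu=(u^0,\mathring\bu)$ with $u^\alpha u_\alpha=-1$. Greek indices run from $0$ to $3$ and Latin indices from $1$ to $3$. The equations of motion are
\begin{equation}\label{cons}
\partial_\alpha\big((p+\varrho)u^\alpha u^\beta+p\,m^{\alpha\beta}\big)=0 .
\end{equation}

\subsection{Definitions and good variables}
Let $c_s=\sqrt{p'(\varrho)}$ be the speed of sound. The logarithmic enthalpy $h$ is defined by $dh=dp/(p+\varrho)$, and it is normalized to vanish at a background density where $c_s<1$. Then \eqref{cons} becomes
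\begin{equation}\label{REE}
u^\kappa\partial_\kappa h+c_s^2\,\partial_\kappa u^\kappa=0,\qquad
u^\kappa\partial_\kappa u^\alpha+(m^{\alpha\kappa}+u^\alpha u^\kappa)\partial_\kappa h=0 .
\end{equation}
The modified vorticity $\bw$ of \cite{DS,Z} has components $w^\alpha=-\epsilon^{\alpha\beta\gamma\delta}u_\beta\partial_\gamma(e^hu_\delta)$.

\begin{definition}
We set
\[
v=e^h\mathring\bu,\qquad U=(h,v),\qquad \omega=\curl v,\qquad V=\mathring\bu/u^0,\qquad \bT=\partial_t+V\cdot\nabla .
\]
The state $U$ ranges over the convex open set $\cO=\{0<c_s<1\}\subset\R^4$, which contains $0$. The space $\cH^{s,\sigma}$ is defined by the norm
\[
\|U\|_{s,\sigma}=\|U\|_{H^s(\R^3)}+\|\curl v\|_{H^\sigma(\R^3)} .
\]
\end{definition}

\begin{definition}
The inverse acoustic metric $g^{\alpha\beta}(U)$ is the positive multiple of $c_s^2m^{\alpha\beta}+(c_s^2-1)u^\alpha u^\beta$ with $g^{00}=-1$. We write $\square_U=g^{\alpha\beta}(U)\partial^2_{\alpha\beta}$.
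\end{definition}

\subsection{Wave-transport structure}
The following lemma collects the algebraic facts that we use. It is proved in the Appendix.

\begin{lemma}\label{structure}
{\rm(a)} System \eqref{REE} is equivalent to $L_UU=0$, where $L_U=\partial_t+A^j(U)\partial_j$ has a smooth positive symmetrizer. For any function $U$, the left sides of \eqref{cons}, the left sides of \eqref{REE}, and $L_UU$ are obtained from one another by multiplication with smooth matrix functions of $U$.

{\rm(b)} For $\xi\ne0$, the matrix $A=A^j(U)\xi_j$ has eigenvalues $\tau_-<V\cdot\xi<\tau_+$ in $(-|\xi|,|\xi|)$, where $\tau_\pm$ are the roots of $\tau^2+2g^{0j}\xi_j\tau-g^{jk}\xi_j\xi_k$. The eigenspaces $E_-,E_0,E_+$ have dimensions $1,2,1$. Write vectors as $\phi=(\phi^0,\mathring\phi)$. Then $\phi^0$ vanishes on $E_0$ but not on $E_\pm$, and $E_+\oplus E_-=\{\xi\times\mathring\phi=0\}$.

{\rm(c)} Solutions satisfy $\partial_t\omega=\curl(V\times\omega)$, that is, $\bT\omega=\omega\cdot\nabla V-\omega\dv V$.

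{\rm(d)} For solutions, $\bw=M(U)\omega$ and $\omega=M'(U)\bw$ with smooth matrices $M,M'$.

{\rm(e)} Near $U=0$ there are smooth coordinates $\Xi=\Xi(U)$ and smooth functions $\cG^\alpha(\Xi)$, with $\nabla^2\cG^0>0$, such that \eqref{cons} reads $\partial_\alpha\big(\nabla\cG^\alpha(\Xi)\big)=0$.
\end{lemma}

Let $s>\frac32$ and $0\le\sigma\le s$. By (d) and the usual product estimates, $U\in\cH^{s,\sigma}$ if and only if $(h,\mathring\bu,\bw)\in H^s\times H^s\times H^\sigma$, and the two topologies agree. For $\sigma\le s-1$ the condition on the vorticity is empty. We therefore consider the strip
\begin{equation}\label{strip}
s>\tfrac32,\qquad s-1\le\sigma\le s .
\end{equation}

\subsection{History and motivation}
The theory of symmetric hyperbolic systems gives well-posedness for $s>\frac52$; see \cite{Ma,CB}. For quasilinear wave equations, which describe irrotational flows, this exponent was lowered by Bahouri--Chemin \cite{BC}, Tataru \cite{Ta} and Klainerman--Rodnianski \cite{KR}. Smith--Tataru \cite{ST} reached $s>2$, which is optimal by Lindblad \cite{Li}. For the $H^2$ ill-posedness of the compressible Euler equations, see An--Chen--Yin \cite{ACY}. The incompressible Euler equations, in contrast, are ill-posed when the vorticity lies only in $H^\sigma$ with $\sigma\le\frac32$; see Bourgain--Li \cite{BL}, Kim--Jeong \cite{KJ} and Luo \cite{Luo}.

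For non-relativistic compressible flows with vorticity, the first results below $H^{5/2}$ are due to Disconzi--Luo--Mazzone--Speck \cite{DLMS} and Wang \cite{W}. Wang treated $2<\sigma<s$ and conjectured that $s>2$, $\sigma>\frac32$ is enough; see also the discussion in \cite{AZ}. Andersson--Zhang \cite{AZ} obtained the two cases $s>2$, $\sigma=2$ and $s=\frac52$, $\sigma>\frac32$.

In the relativistic case, Yu \cite{Yu} used the formulation of Disconzi--Speck \cite{DS} to treat $s,\sigma>2$ under an additional H\"older condition. Zhang \cite{Z} proved well-posedness for $2<\sigma<s\le\frac52$ and for $\sigma=2<s<\frac52$, asked whether these results are sharp, and suggested that they extend to $H^{2+}\times H^{2+}\times H^{\frac32+}$. Two-dimensional results are in \cite{Z2}. To our knowledge, for neither system was any pair with $2<s<\frac52$ and $\frac32<\sigma<2$ known to be well-posed or ill-posed.

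\subsection{Statement of results}
Let $d=(\partial_t,\nabla)$, and let $L^pL^q$ stand for $L^p_tL^q_x$ on the time interval under discussion. A function is called \emph{smooth} if, after subtracting a constant state, it lies in $C^j_tH^N_x$ for all $j,N$. It has \emph{frequency} $\nu\ge2$ if its spatial Fourier transform is supported in $C^{-1}\nu\le|\xi|\le C\nu$. The constant $C$ is enlarged finitely many times, and implicit constants may depend on it. Put
\begin{equation}\label{sstar}
s_*(\sigma)=\frac32+\frac2{\sigma+2},\qquad\text{so that}\qquad s_*(2)=2,\quad s_*(\tfrac32)=\frac{29}{14}.
\end{equation}

\begin{theorem}\label{thm1}
Assume \eqref{strip}, $\sigma>\frac32$ and $s>s_*(\sigma)$. Fix $k>s_*(\min\{\sigma,2\})-1$, a compact set $K\subset\cO$, and $M_0>0$. There are $T,M_1>0$ such that the following holds for every $U_0$ with values in $K$ and $\|U_0\|_{s,\sigma}\le M_0$.
\begin{enumerate}
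\item System \eqref{REE} has a solution $U\in C([0,T];\cH^{s,\sigma})$ with $U(0)=U_0$ and
\begin{equation}\label{mainbound}
\|U\|_{L^\infty\cH^{s,\sigma}}+\|dU\|_{L^2L^\infty}\le M_1 .
\end{equation}
\item It is the only solution in $C([0,T];H^s)$ with $dU\in L^1L^\infty$.
\item Every smooth function $f$ of frequency $\lambda$ satisfies
\begin{equation}\label{mainstr}
\|df\|_{L^2L^\infty}\le M_1\lambda^k\big(\|df(0)\|_{L^2}+\|\square_Uf\|_{L^1L^2}\big).
\end{equation}
\item The map $U_0\mapsto U$ is continuous from $\cH^{s,\sigma}$ to $C([0,T];\cH^{s,\sigma})$.
\end{enumerate}
\end{theorem}

In the second result, a \emph{solution} is any $U\in L^\infty([0,T];H^s)$ with values in a compact subset of $\cO$ such that $L_UU=0$. No Lipschitz bound is assumed. Since $\partial_tU\in L^\infty L^2$, such a solution belongs to $C([0,T];L^2\cap L^\infty)$.

\begin{theorem}\label{thm2}
Assume \eqref{strip}, and suppose that $\sigma\le\frac32$ or $s<s_*(\sigma)$. There are compactly supported data $U_0$, arbitrarily small in $\cH^{s,\sigma}$, such that \eqref{REE} has no solution in $L^\infty([0,T];\cH^{s,\sigma})$ with $U(0)=U_0$ for any $T>0$. If $\sigma>\frac32$, there is not even a solution in $L^\infty([0,T];H^s)$.
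\end{theorem}

\begin{remark}
(1) For each $s\in(2,\frac52)$, Theorem \ref{thm1} allows some $\sigma<2$. For $\frac{29}{14}\le s\le\frac52$ it allows every $\sigma\in(\frac32,s]$.

(2) For each $\sigma\in(\frac32,2)$, Theorem \ref{thm2} gives ill-posedness for $2<s<s_*(\sigma)$. So the expectation in \cite{Z} fails, and $\sigma=2$ is the smallest exponent that works for all $s>2$.

(3) Both theorems hold for the non-relativistic isentropic Euler equations; see Section \ref{classical}. This disproves Wang's conjecture.

(4) The only points of the strip \eqref{strip} that we do not decide are those with $s=s_*(\sigma)$ and $\frac32<\sigma\le2$.

(5) The proof of Theorem \ref{thm1} uses the case $2<\sigma<s$ from \cite{Z}, which is stated as Theorem \ref{zhang} below. The proof of Theorem \ref{thm2} does not. It is self-contained for $\sigma>\frac32$, and it uses \cite{Luo,BL} for $\sigma\le\frac32$.
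\end{remark}

\subsection{Strategy of the proof}
\subsubsection{Outline proof of Theorem \ref{thm1}}
\emph{Step 1: Energy estimates.} The acoustic part of $V$ is, up to acceptable errors, the material derivative of a smoother field. A normal form correction then turns each dyadic piece of $\omega$ into a quantity that is almost transported. The separation of the acoustic and vortical parts of the velocity goes back to \cite{W}, and the frequency envelopes to Tao \cite{Tao}.

\emph{Step 2: Local energy estimates.} Sound crosses the flow lines transversally. This yields a Morawetz-type estimate on tubes around flow lines, and a bilinear $L^2$ estimate in the spirit of \cite{PV}.

\emph{Step 3: Strichartz estimates.} Fix a frequency $\lambda$. On a space-time cube of side at most about $\lambda^{-\frac{2-\sigma}{2+\sigma}}$ that carries little vorticity, we compare $U$ with an exact solution having the same acoustic data and smoother vorticity. The bilinear estimate transfers the Strichartz estimate of \cite{Z} from this solution to $U$. The other cubes are subdivided, and Step 2 shows that they contribute no more than the large ones. Summation over frequency-dependent time intervals comes from \cite{BC,Ta}, and comparison with regularized exact solutions appears in \cite{AIT,AZ,Z}. The localization in space and the use of transversality are what give the exponent \eqref{sstar}.

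\subsubsection{Outline proof of Theorem \ref{thm2}}
The exponent can be guessed as follows. A jet of radius $r$ and speed $(\lambda r)^{-2}$ traps sound of frequency $\lambda$, much like the linear examples of Smith--Sogge \cite{SS} and Smith--Tataru \cite{ST0}. The jet is small in $H^{\sigma+1}$ if $r\gg\lambda^{-2/(\sigma+2)}$. A trapped pulse that steepens in unit time has $H^s$ norm $\lambda^{s-3/2}r$. Both can be small exactly when $s<s_*(\sigma)$.

Trapping does not by itself produce steepening, because the pulse changes sign at each focus. We modulate the jet along its axis so that almost all of the nonlinear interaction takes place at one phase of the focusing cycle. The profile then obeys the Burgers equation approximately. The relative entropy method of Dafermos and DiPerna \cite{Da,DP} shows that any solution follows this profile. As in \cite{BL}, we finish by superposing infinitely many such data.

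\subsection{Organization of the paper}
Section \ref{sec2} contains the preliminaries and Section \ref{sec3} the energy estimates. Section \ref{sec4} reduces Theorem \ref{thm1} to a Strichartz estimate for linear waves, which is proved in Section \ref{sec5}. Theorem \ref{thm2} is proved in Section \ref{sec6}. The Appendix contains the proof of Lemma \ref{structure} and the non-relativistic case.

\section{Preliminaries}\label{sec2}
We use the following classical facts \cite{Ma}. Smooth data have a unique smooth solution. It can be continued as long as it stays in a compact subset of $\cO$ and $dU\in L^1L^\infty$. The equations $L_UU=0$, $L_U\phi=B(t,x)\phi$ and $\square_Uf=0$ have propagation speed at most $1$. If $\|dU\|_{L^1L^\infty}\lesssim1$, then for every $t_0$
\begin{equation}\label{energy}
\begin{split}
\|\phi\|_{\cE_U}&:=\|\phi\|_{L^\infty L^2}+\|L_U\phi\|_{L^1L^2}\lesssim\|\phi(t_0)\|_{L^2}+\|L_U\phi\|_{L^1L^2},\\
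\|f\|_{\cW_U}&:=\|df\|_{L^\infty L^2}+\|\square_Uf\|_{L^1L^2}\lesssim\|df(t_0)\|_{L^2}+\|\square_Uf\|_{L^1L^2}.
\end{split}
\end{equation}
Moreover, the flow $X(t,y)$ of $V$ has Jacobian comparable to $1$. Integration along it gives
\begin{equation}\label{maximal}
\big\|\sup_t|\psi(t,X(t,y))|\big\|_{L^2_y}\lesssim\|\psi(0)\|_{L^2}+\|\bT\psi\|_{L^1L^2}.
\end{equation}
From now on $m=m(t)=1+\|dU(t)\|_{L^\infty}$.

\subsection{Commutator and product estimates}
Let $P_\nu$, $\nu=1,2,4,\dots$, be the inhomogeneous Littlewood--Paley operators, with symbols supported in $\nu/2\le|\xi|\le2\nu$ for $\nu\ge2$. Put $f_\nu=P_\nu f$ and $f_{<\nu}=\sum_{\nu'<\nu}f_{\nu'}$, and similarly for other ranges. We write $\tP_\nu$ for a real smooth annular multiplier at scale $\nu$ that equals $1$ on the relevant frequencies, and $k_\nu(x)=\nu^3\langle\nu x\rangle^{-10}$. We fix cutoffs $0\le\chi,\chi_1\le1$, with $\chi\in C_c^\infty(B(0,20))$ equal to $1$ on $B(0,10)$ and $\chi_1\in C_c^\infty(B(0,3))$ equal to $1$ on $B(0,2)$.

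\begin{lemma}
Let $M_\nu=q(D/\nu)$ with $q\in C_c^\infty$, and let $1\le p\le\infty$. Then
\begin{gather}
\nu\|[M_\nu,a]f\|_{L^p}+\|[M_\nu,a]\nabla f\|_{L^p}\lesssim\|\nabla a\|_{L^\infty}\|f\|_{L^p},\label{C1}\\
\|[P_\nu,a]\nabla f\|_{L^2}\lesssim\|\nabla a\|_{L^\infty}\|f_{\ge\nu/16}\|_{L^2}+\|(\tP_\nu a)\nabla f_{<\nu/16}\|_{L^2}.\label{C2}
\end{gather}
\end{lemma}
\begin{proof}
The commutator has kernel $\nu^3\check q(\nu(x-y))(a(y)-a(x))$. This gives \eqref{C1}, after an integration by parts for the second term. For \eqref{C2}, apply \eqref{C1} to $f_{\ge\nu/16}$ and note that $[P_\nu,a]\nabla f_{<\nu/16}=P_\nu((\tP_\nu a)\nabla f_{<\nu/16})$.
\end{proof}
Since $g^{00}=-1$, \eqref{C1} implies
\begin{equation}\label{Wmult}
\|M_\nu f\|_{\cW_U}\lesssim\|f\|_{\cW_U}.
\end{equation}

An \emph{envelope} is a positive sequence $(c_\nu)\in\ell^2$ with $c_{\nu'}\le\max(\nu/\nu',\nu'/\nu)^{1/4}c_\nu$. Given an envelope, put $[f]_j=\sup_\nu\nu^jc_\nu^{-1}\|f_\nu\|_{L^2}$.

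\begin{lemma}\label{moser}
If $j\ge1$, $F\in C_c^\infty$ and $\|f\|_{L^\infty}\lesssim1$, then $[F(f)-F(0)]_j\lesssim[f]_j$.
\end{lemma}
\begin{proof}
We have $F(f)-F(0)=\sum a_\nu f_\nu$ with $a_\nu=\int_0^1F'(f_{<\nu}+\theta f_\nu)\,d\theta$ and $|\nabla^Na_\nu|\lesssim\nu^N$. Hence $\|P_\lambda(a_\nu f_\nu)\|_{L^2}\lesssim\min(1,\nu/\lambda)^N\|f_\nu\|_{L^2}$. Take $N>j+1$ and sum over $\nu$.
\end{proof}

\begin{lemma}\label{local}
{\rm(a)} If $\zeta\in C_c^\infty$, $j\ge0$ and $2\le p\le\infty$, then $\|\zeta F\|_{H^j}\lesssim_\zeta\|F\|_{L^p}+\|F\|_{\dot H^j}$. In particular, $\|\zeta f(x_0+\ell\,\cdot)\|_{H^j}\lesssim_\zeta\|f\|_{H^j}$ for $j>\frac32$ and $\ell\le1$.

{\rm(b)} There is $N_0\ge2$ such that, if $f$ has frequency $\lambda$ and $\lambda\ell\ge N_0$, then
\[
\big|df-\tP_\lambda d\big(\chi_1(\tfrac{\cdot-x_0}\ell)f\big)\big|(t,x)\le\tfrac12\|df(t)\|_{L^\infty}\qquad\text{for }|x-x_0|\le\ell .
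\]
\end{lemma}
\begin{proof}
For (a), estimate $P_1F$ in $C^N$ and the rest of $F$ in $H^j$. In (b), the function $d\big((1-\chi_1(\frac{\cdot-x_0}\ell))f\big)$ vanishes on $B(x_0,2\ell)$ and is bounded by $C\|df\|_{L^\infty}$. The kernel of $\tP_\lambda$ has mass $O((\lambda\ell)^{-1})$ outside $B(0,\ell)$.
\end{proof}

\subsection{Acoustic and vortical parts}
Let $\Pi(U,\xi)$ be the projection onto $E_0$ along $E_+\oplus E_-$, and let $e$ be the functional $\phi\mapsto\phi^0$. By Lemma \ref{structure}(b),
\begin{gather}
\Pi(A-V\cdot\xi)=0,\qquad \Pi\phi=R_1(\xi\times\mathring\phi),\qquad I-\Pi=R_2(A-V\cdot\xi),\label{S1}\\
I-\Pi=R_0\,e+R_3\,eA,\qquad e\big(A^2+2g^{0j}\xi_jA-g^{jk}\xi_j\xi_k\big)=0 .\label{S2}
\end{gather}
Here $R_0$ is a smooth symbol homogeneous of degree $0$ in $\xi$, and $R_1,R_2,R_3$ have degree $-1$. The first identity in \eqref{S2} holds because the common kernel of $e$ and $eA$ is $E_0$. We take $R_2=0$ on $E_0$, so that $R_2$ is odd in $\xi$.

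Let $a(U,\xi)$ have degree $j$, and let $\phi$ have frequency $\nu$. The operator $a(U,D)$ acts on $\phi$ through a kernel $\mathcal K(U(t,x),x-y)$ with $|\mathcal K|+|\partial_U\mathcal K|\lesssim\nu^jk_\nu$. Therefore
\begin{gather}
|a(U,D)\phi|\lesssim\nu^jk_\nu*|\phi|,\label{ptwise}\\
\big\|a(U,D)\tP_\nu\big(B^l(U)\partial_l\phi\big)-i(aB^l\xi_l)(U,D)\phi\big\|_{L^p}\lesssim\nu^jm\|\phi\|_{L^p}.\label{compose}
\end{gather}
The second bound, valid for smooth matrices $B^l$, follows by replacing $B^l(U(y))$ with $B^l(U(x))$ under the integral. We insert $\partial_t\phi=\tP_\nu(L_U\phi-A^l\partial_l\phi)$ in $\bT(a(U,D)\phi)$ and use \eqref{compose} to get
\begin{equation}\label{calc}
\big\|\bT\big(a(U,D)\phi\big)+i\big(a(A-V\cdot\xi)\big)(U,D)\phi\big\|_{L^2}\lesssim\nu^j\big(m\|\phi\|_{L^2}+\|L_U\phi\|_{L^2}\big).
\end{equation}
We call $\phi^\flat=\Pi(U,D)\phi$ the \emph{vortical part} of $\phi$, and $\phi^\sharp=\phi-\phi^\flat$ its \emph{acoustic part}. By \eqref{S1}, \eqref{ptwise} and \eqref{calc},
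\begin{equation}\label{flat}
\|\phi^\flat\|_{L^p}\lesssim\nu^{-1}\|\curl\mathring\phi\|_{L^p},\qquad
\|\phi^\flat\|_{L^\infty L^2}+\|\bT\phi^\flat\|_{L^1L^2}\lesssim\|\phi\|_{\cE_U}.
\end{equation}

\subsection{Solutions with regular vorticity}
We quote the part of the first main theorem of \cite{Z} that we need. It is rewritten by means of Lemma \ref{structure}(d) and the embedding $L^\infty\cap\dot B^{s_0-2}_{\infty,2}\subset C^{s_0-2}$.

\begin{theorem}[\cite{Z}]\label{zhang}
Let $2<s_0<s_1\le\frac52$, let $K'\subset\cO$ be compact, and let $M>0$. There is $T>0$ such that all data with values in $K'$ and $\|U_0\|_{s_1,s_0}\le M$ have a solution $U\in C([0,T];\cH^{s_1,s_0})$ with $\|dU\|_{L^2C^{s_0-2}}\lesssim1$. For $a>1$ and $t_0\in[0,T)$, the solutions of $\square_Uf=0$ satisfy
\[
\|\langle\nabla\rangle^{-a}df\|_{L^2([t_0,T];L^\infty)}\lesssim\|(f,\partial_tf)(t_0)\|_{H^1\times L^2}.
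\]
The constants depend only on $s_0,s_1,K',M$ and $a$.
\end{theorem}

We may assume that the set $K$ in Theorem \ref{thm1} is convex and contains $0$. Choose $\delta_0>0$, and then $\delta_1>0$, so that $\bar U\in K$, $|U-\bar U|\le\delta_1$ and $|\xi|=1$ imply
\begin{equation}\label{deltas}
U\in\cO,\qquad |V(U)-V(\bar U)|\le\delta_0,\qquad \pm\big(\tau_\pm(U,\xi)-V(\bar U)\cdot\xi\big)\ge2\delta_0 .
\end{equation}
A \emph{background near $\bar U$} is a smooth solution on $[0,T]$, $T\le1$, with $|U-\bar U|\le\delta_1$ and $\|dU\|_{L^2L^\infty}\lesssim1$. All estimates below are uniform in $\bar U\in K$ and in $T$.

\begin{corollary}\label{comparison}
Let $0<\ep<\frac18$. There is $\delta_2>0$ with the following property. If $\bar U\in K$, $U_0'-\bar U\in C_c^\infty(B(0,20))$ and $\|U_0'-\bar U\|_{2+3\ep,2+2\ep}\le\delta_2$, then the solution $U'$ with data $U_0'$ is a background near $\bar U$ on $[0,1]$, and
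\begin{gather}
\|U'-\bar U\|_{L^\infty H^2}+\|dU'\|_{L^2C^{2\ep}}\lesssim1,\label{Uprime}\\
\|df\|_{L^2L^\infty}\lesssim\nu^{1+\ep/2}\|f\|_{\cW_{U'}}\quad\text{for smooth $f$ of frequency }\nu.\label{goodstr}
\end{gather}
\end{corollary}
\begin{proof}
Apply Theorem \ref{zhang} with $(s_1,s_0)=(2+3\ep,2+2\ep)$, with $K'$ the closed $\delta_1$-neighborhood of $K$, and with $M=1+\sup_K\|\chi\bar U\|_{s_1,s_0}$. After decreasing $T$, we have $T\le\frac1{10}$ and the solutions stay in a fixed compact subset of $\cO$. For small $\delta_2$, the theorem applies to the data $\chi\bar U+(U_0'-\bar U)(\cdot/T)$, and the solution is smooth by the continuation criterion.

Let $\widetilde U(t,x)$ be this solution evaluated at $(Tt,Tx)$. By finite speed of propagation, $\widetilde U=\bar U$ for $21\le|x|\le99$ and $0\le t\le1$. So $U'$ equals $\widetilde U$ for $|x|\le99$ and $\bar U$ elsewhere. This gives the bound for $dU'$. The classical energy estimate then gives $\|U'-\bar U\|_{L^\infty H^2}\lesssim\delta_2$, and hence $|U'-\bar U|\le\delta_1$.

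Split the data of a solution of $\square_{U'}f=0$ into a part supported in $|x|\le30$ and a part supported in $|x|\ge25$. The first part evolves by $\square_{\widetilde U}$, and the second by the constant coefficient operator $\square_{\bar U}$. Theorem \ref{zhang} and the classical Strichartz estimate apply to them with $a=1+\frac\ep2$. Duhamel's principle gives \eqref{goodstr}.
\end{proof}

\section{Energy estimates}\label{sec3}
\subsection{Energy estimate for Theorem \ref{thm1}}
\begin{theorem}\label{energythm}
Let $\frac32<\sigma\le s$. Let $U$ be a smooth solution on $[0,T]$, $T\le1$, which tends to $\bar U$ at infinity and takes values in a fixed compact subset of $\cO$. Assume that $\|dU\|_{L^1L^\infty}+\|\omega(0)\|_{L^\infty}\lesssim1$ and that, for some envelope, $[U(0)-\bar U]_s\le1$ and $[\omega(0)]_\sigma\le1$. Then
\begin{equation}\label{E1}
\nu^s\|P_\nu(U-\bar U)\|_{\cE_U}+\nu^\sigma\|\omega_\nu\|_{L^\infty L^2}\lesssim c_\nu .
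\end{equation}
Moreover, for $\nu\ge2$ there are divergence-free fields $\psi_\nu$ of frequency $\nu$ such that
\begin{equation}\label{E2}
\nu^s\|\omega_\nu-\psi_\nu\|_{L^\infty L^2}+\nu^\sigma\big(\|\psi_\nu\|_{L^\infty L^2}+\|\bT\psi_\nu\|_{L^1L^2}\big)\lesssim c_\nu .
\end{equation}
\end{theorem}
\begin{proof}
\emph{Step 1: The bound for $U$.} By \eqref{C2} and Lemma \ref{moser}, every $F\in C^\infty(\cO)$ satisfies
\begin{equation}\label{paralin}
\|[P_\nu,F(U)]\nabla U\|_{L^2}\lesssim m\,\nu^{-s}c_\nu[U-\bar U]_s .
\end{equation}
Since $L_UU_\nu=-[P_\nu,A^j(U)]\partial_jU$, estimate \eqref{energy} and Gronwall's inequality give $[U(t)-\bar U]_s\lesssim1$. Hence $\|L_UU_\nu\|_{L^2}\lesssim m\nu^{-s}c_\nu$, and the first half of \eqref{E1} follows.

\emph{Step 2: A primitive of the velocity.} Let $\nu\ge2$, and let $V'$ be the differential of $U\mapsto V$. By \eqref{paralin}, $\partial_jV_\nu=V'(U)\partial_jU_\nu+O_{L^2}(m\nu^{-s}c_\nu)$. We apply $\Delta^{-1}\partial_j\tP_\nu$ and use \eqref{C1} to obtain
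\[
V_\nu=V'(U)U_\nu^\sharp+V'(U)U_\nu^\flat+O_{L^2}(m\nu^{-s-1}c_\nu).
\]
Define the real field $Y_\nu=\tP_\nu\big((iV'R_2)(U,D)U_\nu\big)$. By \eqref{S1}, \eqref{calc} and \eqref{C1},
\[
\bT Y_\nu=\tP_\nu\big(V'(U)U_\nu^\sharp\big)+O_{L^2}(m\nu^{-s-1}c_\nu).
\]
With $V_\nu=\tP_\nu V_\nu$ and \eqref{flat}, we conclude that
\begin{equation}\label{Y}
\|Y_\nu\|_{L^2}\lesssim\nu^{-s-1}c_\nu,\qquad\|V_\nu-\bT Y_\nu\|_{L^2}\lesssim m\nu^{-s-1}c_\nu+\nu^{-1}\|\omega_\nu\|_{L^2}.
\end{equation}

\emph{Step 3: The normal form.} Lemma \ref{structure}(c) gives $|\omega|\lesssim1$ and $|\bT\omega|\lesssim m$. Fix $\nu\ge1$ and write $\omega=\omega^l+\omega^h$ with $\omega^l=\omega_{<\nu/16}$. By \eqref{C1} with $p=\infty$, we have $|\omega^l|\lesssim1$ and $|\bT\omega^l|\lesssim m$. Since
\[
\curl(V\times\omega^h)=-V\cdot\nabla\omega^h+\omega^h\cdot\nabla V-\omega^h\dv V,
\]
another application of \eqref{C1} shows that
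\[
\bT\omega_\nu=\sum_{\nu/4\le\nu'\le4\nu}P_\nu\curl(V_{\nu'}\times\omega^l)+O_{L^2}\big(m\|\omega^h\|_{L^2}\big).
\]
The sum is absent for $\nu\le16$. With the same range of $\nu'$, set
\[
\psi_\nu=\omega_\nu-\sum_{\nu'}P_\nu\curl(Y_{\nu'}\times\omega^l).
\]
Then $\dv\psi_\nu=0$, and $\|\omega_\nu-\psi_\nu\|_{L^2}\lesssim\nu^{-s}c_\nu$ by \eqref{Y}. Apply $\bT$ to the correction. The commutator with $P_\nu\curl$ and the term containing $\bT\omega^l$ are both $O_{L^2}(m\nu\|Y_{\nu'}\|_{L^2})$. The remaining term combines with $\bT\omega_\nu$ to give $P_\nu\curl((V_{\nu'}-\bT Y_{\nu'})\times\omega^l)$. Since $\sigma\le s$, \eqref{Y} yields
\[
\|\bT\psi_\nu\|_{L^2}\lesssim m\,\nu^{-\sigma}c_\nu\big(1+[\omega]_\sigma\big).
\]
By \eqref{maximal}, $[\omega(t)]_\sigma\lesssim1+\int_0^tm\,[\omega]_\sigma\,dt'$. Gronwall's inequality completes the proof of \eqref{E1} and \eqref{E2}.
\end{proof}

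To nonconstant data $U_0$ we attach the envelope
\[
c_\nu[U_0]=\sum_{\nu'}\min(\nu/\nu',\nu'/\nu)^{1/4}\big(\nu'^s\|P_{\nu'}(U_0-\bar U)\|_{L^2}+\nu'^\sigma\|P_{\nu'}\curl v_0\|_{L^2}\big).
\]
It satisfies $\|c[U_0]\|_{\ell^2}\lesssim\|U_0-\bar U\|_{s,\sigma}$ and $\|c[U_0]-c[\widetilde U_0]\|_{\ell^2}\lesssim\|U_0-\widetilde U_0\|_{s,\sigma}$.

\subsection{Local energy estimates}
Fix $\bar U\in K$. A Lipschitz curve $\gamma(t)$ is \emph{slow} if $|\dot\gamma-V(\bar U)|\le\delta_0$. By \eqref{deltas}, the flow lines of every background near $\bar U$ are slow. Define
\[
\|G\|_{LE}=\|G\|_{L^\infty L^2}+\sup_{\gamma\text{ slow}}\ \sup_{r>0}\ r^{-1/2}\|G\|_{L^2(\{|x-\gamma(t)|<r\})}.
\]
This norm is monotone in $|G|$ and invariant under spatial translations, so convolution with $k_\nu$ is bounded on it. By H\"older's inequality, the supremum is at most $C\|G\|_{L^2L^3}$.

\begin{lemma}\label{LE}
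If $U$ is a background near $\bar U$ and $f$ is smooth of frequency $\nu$, then $\|df\|_{LE}\lesssim\|f\|_{\cW_U}$.
\end{lemma}
\begin{proof}
By \eqref{Wmult}, a finite angular decomposition and a rotation, we may assume that $\hat f$ is supported in $|(\xi_2,\xi_3)|\le\theta\xi_1$, where $\theta$ is a small constant. Write $\nabla'=(\partial_2,\partial_3)$. Fix a slow curve $\gamma$, and put $\beta=\dot\gamma_1$ and
\[
n(G)=\sup_{z\in\R}\|G(t,\gamma_1(t)+z,x_2,x_3)\|_{L^2(dt\,dx_2\,dx_3)} .
\]
The current $J^\alpha=g^{\alpha\kappa}\partial_\kappa f\,\partial_1f-\frac12\delta_1^\alpha g^{\kappa\iota}\partial_\kappa f\partial_\iota f$ satisfies $|\partial_\alpha J^\alpha|\lesssim|df||\square_Uf|+m|df|^2$. A direct computation gives, with $\tau_\pm=\tau_\pm(U,e_1)$,
\[
J^1-\beta J^0=\tfrac12(\partial_tf+\beta\partial_1f)^2+\tfrac12(\tau_+-\beta)(\beta-\tau_-)(\partial_1f)^2+O(|\nabla'f||df|).
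\]
Both $\tau_+-\beta$ and $\beta-\tau_-$ are at least $\delta_0$. We integrate $\partial_\alpha J^\alpha$ over $\{x_1<\gamma_1(t)+z\}$ and obtain $n(df)\lesssim\|f\|_{\cW_U}+n(\nabla'f)$.

Plancherel's theorem in $(x_2,x_3)$ gives $n(\nabla'f)\lesssim\theta\nu\,n(f)$. Also, $\nu f$ is the convolution in $x_1$ of $\partial_1f$ with a kernel bounded in $L^1(\R)$. So $n(\nabla'f)\lesssim\theta\,n(df)$, and this term can be absorbed. Finally, integrate over $|z|<r$.
\end{proof}

Estimates for scalar waves carry over to the acoustic part of solutions of the system.

\begin{lemma}\label{transfer}
Let $U$ be a background. Let $N$ be the $LE$ norm and $B\ge1$, or let $N$ be the $L^2L^\infty$ norm and $B\ge\nu$. Suppose that $N(df)\lesssim B\|f\|_{\cW_U}$ for all smooth $f$ of frequency $\nu$. Then $N(\phi^\sharp)\lesssim B\|\phi\|_{\cE_U}$ for all smooth $\phi$ of frequency $\nu$.
\end{lemma}
\begin{proof}
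Put $\pi=-eA^j\partial_j\phi$ and $\mathcal D=m\|\phi\|_{L^2}+\|L_U\phi\|_{L^2}$. Commuting $L_U$ first with $\nabla$ and then with $\nabla\tP_\nu$, we get $\|\nabla L_U\phi\|_{L^2}\lesssim\nu\mathcal D$. Hence $\partial_t\pi=eA^jA^k\partial^2_{jk}\phi+O_{L^2}(\nu\mathcal D)$. The second identity in \eqref{S2} now gives
\[
\partial_t\phi^0=\pi+F,\qquad\partial_t\pi=2g^{0j}\partial_j\pi+g^{jk}\partial^2_{jk}\phi^0+G,\qquad\|\nabla F\|_{L^2}+\|G\|_{L^2}\lesssim\nu\mathcal D .
\]
By Duhamel's principle, $(\pi,\nabla\phi^0)(t)=df(t)+\int_0^tdf^{t'}(t)\,dt'$. Here $f$ and $f^{t'}$ solve the homogeneous wave equation, with data $(\phi^0,\pi)(0)$ at time $0$ and $(F,G)(t')$ at time $t'$ respectively. The hypothesis, \eqref{Wmult} and \eqref{energy} imply
\[
\nu N(\phi^0)+N(\tP_\nu\pi)\lesssim B\nu\|\phi\|_{\cE_U}.
\]
By the first identity in \eqref{S2} and by \eqref{compose},
\[
\phi^\sharp=R_0(U,D)\phi^0+iR_3(U,D)\tP_\nu\pi+\mathrm{err},\qquad\|\mathrm{err}\|_{L^p}\lesssim\nu^{-1}m\|\phi\|_{L^p}.
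\]
The first two terms are bounded by \eqref{ptwise}. Bernstein's inequality gives $\|\mathrm{err}\|_{L^2L^\infty}\lesssim\nu^{1/2}\|\phi\|_{\cE_U}$ and $\|\mathrm{err}\|_{L^2L^3}\lesssim\|\phi\|_{\cE_U}$. Together with $\|\phi^\sharp\|_{L^\infty L^2}\lesssim\|\phi\|_{\cE_U}$, this proves both cases.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec4}
\subsection{Reduction to smooth initial data}
\begin{proposition}\label{smooth}
Under the assumptions of Theorem \ref{thm1}, there are $T\le1$, $M_1$ and a compact set $K'\subset\cO$ such that, if $U_0$ is also smooth, then the solution is smooth on $[0,T]$, takes values in $K'$, and satisfies \eqref{mainbound} and \eqref{mainstr}.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm1} by using Proposition \ref{smooth}]
Two solutions satisfy $|L_U(U-\widetilde U)|\lesssim|U-\widetilde U||\nabla\widetilde U|$. If both have derivatives in $L^1L^\infty$, the energy inequality gives $\|U-\widetilde U\|_{L^\infty L^2}\lesssim\|U_0-\widetilde U_0\|_{L^2}$. This proves uniqueness. For the solutions of Proposition \ref{smooth}, we use this bound at frequencies up to $N$ and \eqref{E1} above $N$:
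\begin{equation}\label{difference}
\|U-\widetilde U\|_{L^\infty\cH^{s,\sigma}}\lesssim N^{s+1}\|U_0-\widetilde U_0\|_{L^2}+\Big(\sum_{\nu>N}c_\nu[U_0]^2+c_\nu[\widetilde U_0]^2\Big)^{1/2}.
\end{equation}
Along a convergent sequence of data the envelopes converge in $\ell^2$, so the last term tends to $0$ uniformly as $N\to\infty$.

Given rough data, mollify them with a positive kernel. The values stay in $K$ and the norm does not increase. By \eqref{difference}, the corresponding solutions converge in $C([0,T];\cH^{s,\sigma})$ to a solution. The bounds \eqref{mainbound}, \eqref{mainstr} and \eqref{difference} pass to the limit, and \eqref{difference} gives continuous dependence.
\end{proof}

\subsection{Reduction to small data}
In the next two propositions and in Section \ref{sec5} we assume only that
\begin{equation}\label{params}
\tfrac32<\sigma<2,\qquad0<4\ep<\min\{s-s_*,\ \sigma-\tfrac32\},\qquad s_*=s_*(\sigma).
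\end{equation}

\begin{proposition}\label{small}
There is $\delta_*>0$ such that the following holds. If $\bar U\in K$, $U_0$ is smooth and $\|U_0-\bar U\|_{s,\sigma}\le\delta\le\delta_*$, then the solution is smooth on $[0,1]$, $|U-\bar U|\le\delta_1$, $\|dU\|_{L^2L^\infty}\lesssim\delta$, and
\begin{equation}\label{lossy}
\|df\|_{L^2L^\infty}\lesssim\lambda^{s_*-1+2\ep}\|f\|_{\cW_U}\quad\text{for smooth $f$ of frequency }\lambda.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{smooth} by using Proposition \ref{small}]
By Theorem \ref{energythm}, the $\cH^{s,\sigma}$ bound follows from the other assertions. To prove these we may lower $\sigma$. If $\sigma\ge2$, then $s>2$, and we replace $\sigma$ by a number slightly below $2$. So we can assume \eqref{params} and $k\ge s_*-1+2\ep$.

\emph{Step 1: Scaling and localization.} Let $U^T(t,x)=U(Tt,Tx)$ with $T\le1$. For $y\in\mathbb Z^3$ put
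\[
\bar U_y=U_0^T(y),\qquad U_0^y=\bar U_y+\chi(\cdot-y)(U_0^T-\bar U_y).
\]
Let $\zeta\in C_c^\infty$ equal $1$ on $B(0,21)$. Since $\sigma\le s$, the Poincar\'e and Sobolev inequalities give
\[
\delta_y:=\|U_0^y-\bar U_y\|_{s,\sigma}\lesssim\|\zeta(\cdot-y)\nabla U_0^T\|_{H^{s-1}}+\|\zeta(\cdot-y)\curl v_0^T\|_{H^\sigma}.
\]
Hence $\sum_y\delta_y^2\le C(T,M_0)$. Lemma \ref{local}(a), with $p=6$ and $p=\infty$, also gives $\delta_y\lesssim T^{1/2}M_0$. Fix $T$ so that $\delta_y\le\delta_*$ for all $y$.

\emph{Step 2: Using Proposition \ref{small}.} The solution $U^y$ with data $U_0^y$ exists on $[0,1]$. It coincides with $U^T$ on $B(y,9)$ as long as $U^T$ is smooth. So $U^T$ stays within $\delta_1$ of $K$, and $\|dU^T\|^2_{L^2L^\infty}\lesssim\sum\delta_y^2$. By the continuation criterion, $U^T$ is smooth on $[0,1]$.

Let $f$ have frequency $\lambda\ge N_0$, and put $f^y=\chi_1(\cdot-y)f$. Then $\square_{U^y}f^y=\square_{U^T}f^y$. Lemma \ref{local}(b), \eqref{lossy} and \eqref{Wmult} give
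\[
\|df\|_{L^2L^\infty}^2\le4\sum_y\|\tP_\lambda df^y\|^2_{L^2L^\infty}\lesssim\lambda^{2k}\sum_y\|f^y\|^2_{\cW_{U^y}}\lesssim\lambda^{2k}\|f\|^2_{\cW_{U^T}}.
\]
The last step uses \eqref{energy} and Minkowski's inequality. Bounded frequencies are covered by Bernstein's inequality. Scaling back gives \eqref{mainstr}.
\end{proof}

\subsection{Reduction to a bootstrap argument}
\begin{proposition}\label{boot}
If $\delta_*$ is small enough, then \eqref{lossy} holds for every smooth solution on $[0,T]$, $T\le1$, such that
\begin{equation}\label{bootstrap}
\|U(0)-\bar U\|_{s,\sigma}\le\delta\le\delta_*,\qquad|U-\bar U|\le\delta_1,\qquad\|dU\|_{L^2L^\infty}\le1 .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{small} by using Proposition \ref{boot}]
Assume \eqref{bootstrap}. Theorem \ref{energythm} applies with $\|c\|_{\ell^2}\lesssim\delta$. By Lemma \ref{transfer}, \eqref{flat} and Bernstein's inequality, for $\lambda\ge2$,
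\[
\|\nabla U_\lambda\|_{L^2L^\infty}\lesssim\lambda\|U_\lambda^\sharp\|_{L^2L^\infty}+\lambda\|U_\lambda^\flat\|_{L^2L^\infty}\lesssim\delta\big(\lambda^{s_*+2\ep-s}+\lambda^{3/2-\sigma}\big)\lesssim\delta\lambda^{-2\ep}.
\]
Therefore $\|dU\|_{L^2L^\infty}+\|U-\bar U\|_{L^\infty L^\infty}\lesssim\delta$. For small $\delta_*$ this improves the last two bounds in \eqref{bootstrap}. A continuity argument extends the solution to $[0,1]$.
\end{proof}

\section{Strichartz estimate for linear waves}\label{sec5}
In this section we prove Proposition \ref{boot}. Assume \eqref{params} and \eqref{bootstrap}, with $\delta>0$. Theorem \ref{energythm} holds with $\|c\|_{\ell^2}\lesssim\delta$. Lemmas \ref{LE} and \ref{transfer} bound $U_\nu^\sharp$ in $LE$, and \eqref{flat} bounds $U_\nu^\flat$ in $L^\infty(L^2\cap L^3)$. Thus
\begin{equation}\label{ULE}
\|\nabla U_\nu\|_{LE}\lesssim\delta(\nu^{1-s}+\nu^{1/2-\sigma})\lesssim\delta\nu^{-1-2\ep},\qquad\nu\ge2 .
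\end{equation}

\subsection{A bilinear estimate}
\begin{lemma}\label{bilinear}
Let $U'$ be as in Corollary \ref{comparison}. For a smooth $\R^4$-valued function $Z$ on $[0,1]\times\R^3$, put $\cN(Z)=\sup_\nu\nu^{1+\ep}\|Z_\nu\|_{\cE_{U'}}$. Then
\[
\sum_\nu\|Z_\nu G\|_{L^2L^2}\lesssim\cN(Z)\|G\|_{LE}.
\]
\end{lemma}
\begin{proof}
The term $\nu=1$ is bounded by Bernstein's inequality. For $\nu\ge2$, write $Z_\nu=\tP_\nu Z_\nu^\sharp+\tP_\nu Z_\nu^\flat$, with the two parts taken with respect to $U'$. By \eqref{goodstr} and Lemma \ref{transfer},
\[
\|(\tP_\nu Z_\nu^\sharp)G\|_{L^2L^2}\lesssim\nu^{1+\ep/2}\|Z_\nu\|_{\cE_{U'}}\|G\|_{L^\infty L^2}.
\]
Let $X'$ be the flow of $V(U')$, and put $z(y)=\sup_t|Z_\nu^\flat(t,X'(t,y))|$. By \eqref{maximal} and \eqref{flat}, $\|z\|_{L^2}\lesssim\|Z_\nu\|_{\cE_{U'}}$. Since $|\tP_\nu Z_\nu^\flat|^2\lesssim k_\nu*|Z_\nu^\flat|^2$ and the curves $X'(\cdot,y)$ are slow,
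\[
\|(\tP_\nu Z_\nu^\flat)G\|^2_{L^2L^2}\lesssim\int z(y)^2\iint k_\nu(x-X'(t,y))|G(t,x)|^2\,dx\,dt\,dy\lesssim\nu^2\|z\|_{L^2}^2\|G\|_{LE}^2 .
\]
Both bounds are summable in $\nu$.
\end{proof}

\subsection{Cubes with little vorticity}
Let $b_\nu=(-\Delta)^{-1}\curl\psi_\nu$, so that $\curl b_\nu=\psi_\nu$. Define
\[
\mathbf e(t,x)=\sum_{\nu\ge2}\sum_{j=0}^4\nu^{2(\sigma+1-j)}|\nabla^jb_\nu(t,x)|^2,\qquad\mathbf e^*(y)=\sup_t\mathbf e(t,X(t,y)).
\]
By \eqref{E2}, \eqref{C1} and \eqref{maximal},
\begin{equation}\label{estar}
\|\mathbf e^*\|_{L^1}\lesssim\sum_\nu c_\nu^2\lesssim\delta^2 .
\end{equation}
Fix the frequency $\lambda$, and set
\[
\alpha=\frac{2-\sigma}{2+\sigma}=2(s_*-2),\qquad\mu=\lambda^{\frac2{2+\sigma}},\qquad\ell_0=\lambda^{-\alpha-\ep}.
\]
Then $\mu\le\lambda$, $\mu^{2-\sigma}=\lambda^{2\alpha}$ and $\mu^{-\sigma}=\lambda^{\alpha-1}$.

A \emph{cube} $Q$ of side $\ell=\ell_Q\le\ell_0$ is the product of an interval $I_Q=[t_Q,t_Q+\ell]\subset[0,T]$ with a spatial cube of side $\ell$ and center $x_Q$. Put $Q^*=I_Q\times B(x_Q,3\ell)$. We call $Q$ \emph{good} if
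\begin{equation}\label{good}
\int_{B(x_Q,20\ell)}\mathbf e(t_Q,x)\,dx\le\delta^2\ell_0,
\end{equation}
and \emph{bad} otherwise.

\begin{proposition}\label{cube}
Let $Q$ be good, with $\lambda\ell\ge2$. If $F$ is smooth on $I_Q\times\R^3$ and supported in $Q^*$, then, with norms taken over $I_Q$,
\begin{equation}\label{cubeest}
\|\tP_\lambda dF\|_{L^2L^\infty}\lesssim\lambda^{1+\ep}\|F\|_{\cW_U}.
\end{equation}
\end{proposition}
\begin{proof}
In this proof $\hat G(t,x)=G(t_Q+\ell t,x_Q+\ell x)$ for $0\le t\le1$, and $\Lambda=\lambda\ell$. Then $\hat U$ is a background near $\bar U$. Since $\ell\le1$ and $\|\hat G\|_{LE}\le\ell^{-3/2}\|G\|_{LE}$, the bounds \eqref{E1} and \eqref{ULE} give
\begin{equation}\label{Uhat}
\|\nabla\hat U\|_{L^\infty L^4}+\|\nabla^2\hat U\|_{L^\infty L^2}\lesssim1,\qquad\|P_\nu\nabla\hat U\|_{LE}\lesssim\delta\nu^{-1-2\ep}\quad(\nu\ge32).
\end{equation}
By scaling, it is enough to prove
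\begin{equation}\label{scaled}
\|\tP_\Lambda d\hat F\|_{L^2L^\infty}\lesssim\Lambda^{1+\ep}\|\hat F\|_{\cW_{\hat U}}.
\end{equation}

\emph{Step 1: The comparison solution.} In this step, all functions are evaluated at the initial time of the cube. Let $U^{\rm reg}=U-(0,\sum_{\nu>1/\ell}b_\nu)$, and define
\[
U_0'=\bar U+\chi(\hat U^{\rm reg}-\bar U)+\Big(0,\sum_{1/\ell<\nu\le\mu}\chi\hat b_\nu\Big),\qquad Z_0=\Big(0,\sum_{\nu>\max(\mu,1/\ell)}\chi\hat b_\nu\Big).
\]
These functions are smooth because $U$ is, and $\hat U(0)=U_0'+Z_0$ on $B(0,10)$. We claim that
\begin{equation}\label{split}
\|U_0'-\bar U\|_{2+3\ep,2+2\ep}\lesssim\delta,\qquad\|Z_0\|_{H^{1+\ep}}\lesssim\delta\Lambda^{-1}.
\end{equation}
By Theorem \ref{energythm}, $\|U^{\rm reg}-\bar U\|_{H^{2+3\ep}}\lesssim\delta$. The vorticity of $U^{\rm reg}$ is
\[
\omega_{\le1/\ell}+\sum_{\nu>1/\ell}(\omega_\nu-\psi_\nu).
\]
After rescaling, the first term is $O(\delta)$ in $C^3$. The second is $O(\delta)$ in $H^{2+2\ep}$, by \eqref{E2}. Lemma \ref{local}(a) therefore gives $\|\chi(\hat U^{\rm reg}-\bar U)\|_{2+3\ep,2+2\ep}\lesssim\delta$.

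For $\nu\ell>1$ and real $j\in[0,4]$, condition \eqref{good}, the Leibniz rule and interpolation give
\[
\|\chi\hat b_\nu\|_{H^j}\lesssim\delta\,(\nu\ell)^j\ell^{-3/2}\nu^{-\sigma-1}\ell_0^{1/2}.
\]
Since $\ell\le\ell_0$, it follows that
\begin{align*}
\sum_{1/\ell<\nu\le\mu}\|\chi\hat b_\nu\|_{H^{3+2\ep}}&\lesssim\delta\,\ell_0^2\,\mu^{2-\sigma+2\ep}\le\delta,\\
\sum_{\nu>\max(\mu,1/\ell)}\|\chi\hat b_\nu\|_{H^{1+\ep}}&\lesssim\delta\,\ell^{-1}\ell_0\,\mu^{\ep-\sigma}\le\delta\Lambda^{-1}.
\end{align*}
This proves \eqref{split}. For small $\delta_*$, Corollary \ref{comparison} provides a solution $U'$ with data $U_0'$.

\emph{Step 2: The difference of the two solutions.} We have
\[
L_{U'}(\hat U-U')=\big(A^j(U')-A^j(\hat U)\big)\partial_j\hat U=\mathcal B(\hat U-U',\nabla\hat U),
\]
where $\mathcal B$ is a bilinear form whose coefficients are smooth functions of $(\hat U,U')$. Let $Z$ solve the linear problem
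\[
L_{U'}Z=\mathcal B(Z,\nabla\hat U),\qquad Z(0)=Z_0 .
\]
By finite speed of propagation, $Z=\hat U-U'$ on $[0,1]\times B(0,9)$. We claim that
\begin{equation}\label{Zbound}
\cN(Z)\lesssim\|Z_0\|_{H^{1+\ep}}\lesssim\Lambda^{-1}.
\end{equation}
By \eqref{Uprime} and \eqref{Uhat}, the coefficients of $\mathcal B$ are bounded multipliers on $L^2$ and $H^2$, and hence on $H^{1+\ep}$. Decompose
\[
Z\,\nabla\hat U=\sum_\nu Z_\nu\,(\nabla\hat U)_{\le16\nu}+\sum_{\nu\ge32}Z_{<\nu/16}\,P_\nu\nabla\hat U .
\]
The terms of the first sum have Fourier support in $|\xi|\lesssim\nu$, so its $H^{1+\ep}$ norm is $O(\|\nabla\hat U\|_{L^\infty}\|Z\|_{H^{1+\ep}})$. Put $m'=1+\|d\hat U\|_{L^\infty}+\|dU'\|_{C^{2\ep}}$, which is bounded in $L^2_t$. We have $\|\tP_\nu A^j(U')\|_{L^\infty}\lesssim m'\nu^{-1-2\ep}$. Using \eqref{C2} for $[P_\nu,A^j(U')]\partial_jZ$, we obtain
\[
\Big(\sum_\nu\nu^{2+2\ep}\|L_{U'}Z_\nu\|_{L^2}^2\Big)^{1/2}\lesssim m'\|Z\|_{H^{1+\ep}}+\sum_{\nu\ge32}\nu^{1+\ep}\|Z_{<\nu/16}P_\nu\nabla\hat U\|_{L^2}.
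\]
By Lemma \ref{bilinear} and \eqref{Uhat}, the time integral of the last sum is $O(\delta\cN(Z))$. Now \eqref{energy} and Gronwall's inequality give
\[
\|Z\|_{L^\infty H^{1+\ep}}+\cN(Z)\lesssim\|Z_0\|_{H^{1+\ep}}+\delta\cN(Z).
\]
The quantity $\cN(Z)$ is finite because $Z$ is smooth. So \eqref{Zbound} holds for small $\delta_*$.

\emph{Step 3: Transfer of the Strichartz estimate.} Let $f=\tP_\Lambda\hat F$. Since $g^{00}=-1$, we have $|\square_{U'}f-\square_{\hat U}f|\lesssim|\hat U-U'||\nabla df|$. Hence
\[
\|f\|_{\cW_{U'}}\lesssim\|f\|_{\cW_{\hat U}}+\|Z\,\nabla df\|_{L^2L^2}+\|\nabla df\|_{L^\infty L^2(|x|\ge9)}.
\]
The first term is $O(\|\hat F\|_{\cW_{\hat U}})$ by \eqref{Wmult}. So is the third, because $\hat F$ is supported in $|x|\le3$ and the kernel of $\nabla\tP_\Lambda$ has mass $O(1)$ in $|x|\ge6$. By Lemma \ref{bilinear}, \eqref{Zbound} and Lemma \ref{LE}, the second term is at most
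\[
C\Lambda^{-1}\|\nabla df\|_{LE}\lesssim\|df\|_{LE}\lesssim\|f\|_{\cW_{\hat U}} .
\]
Now \eqref{goodstr} gives \eqref{scaled}.
\end{proof}

\subsection{Proof of Proposition \ref{boot}}
Let $\ell_1$ be the largest of the numbers $T2^{-j}$, $j\ge0$, that does not exceed $\ell_0$. Then $T/\ell_1\le2/\ell_0$. If $\lambda\ell_1\le2N_0$, then $\lambda T\lesssim1$, and \eqref{lossy} follows from Bernstein's inequality.

Otherwise, tile $[0,T]\times\R^3$ by cubes of side $\ell_1$. Divide each bad cube with $\lambda\ell_Q>2N_0$ into $16$ equal cubes, and repeat. We end with a tiling $\mathcal S$ by cubes of $O(\log\lambda)$ different sizes. Every $Q\in\mathcal S$ has $\lambda\ell_Q>N_0$, and it is good or has $\lambda\ell_Q\le2N_0$. In the latter case \eqref{cubeest} holds by Bernstein's inequality. So \eqref{cubeest} holds for all $Q\in\mathcal S$.

Let $f$ have frequency $\lambda$. Put $f^Q=\chi_1((x-x_Q)/\ell_Q)f$ and $\mathcal D=|df|+\lambda|f|$. By Lemma \ref{LE}, $\|\mathcal D\|_{LE}\lesssim\|f\|_{\cW_U}$. We have $|\square_Uf^Q|\lesssim|\square_Uf|+\ell_Q^{-1}\mathcal D$. Averaging \eqref{energy} over $t_0\in I_Q$, we get
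\[
\|f^Q\|_{\cW_U(I_Q)}\lesssim\ell_Q^{-1/2}\|\mathcal D\|_{L^2(Q^*)}+\|\square_Uf\|_{L^1L^2(Q^*)}.
\]
Lemma \ref{local}(b) and \eqref{cubeest} now give
\begin{equation}\label{sum}
\|df\|^2_{L^2L^\infty}\lesssim\lambda^{2+2\ep}\sum_{Q\in\mathcal S}\Big(\ell_Q^{-1}\|\mathcal D\|^2_{L^2(Q^*)}+\|\square_Uf\|^2_{L^1L^2(Q^*)}\Big).
\end{equation}
For cubes of one size, the sets $Q^*$ have bounded overlap. By Minkowski's inequality, their second terms add up to $O(\|\square_Uf\|^2_{L^1L^2})$. For the cubes of side $\ell_1$, the first terms add up to $O(\ell_0^{-1}\|\mathcal D\|^2_{L^\infty L^2})$.

Every smaller $Q\in\mathcal S$ has a bad parent $Q'$, and $Q^*\subset Q'^*$. Consider the bad cubes $Q'$ of a fixed side $\ell$. Each of them satisfies
\[
\delta^2\ell_0\lesssim\int\mathbf 1_{\{|X(t_{Q'},y)-x_{Q'}|<20\ell\}}\,\mathbf e^*(y)\,dy .
\]
Since $|V|\le1$, for the points $y$ in this integral the set $Q'^*$ lies in the tube $|x-X(t,y)|<25\ell$. Bounded overlap and \eqref{estar} give
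\[
\sum_{Q'}\ell^{-1}\|\mathcal D\|^2_{L^2(Q'^*)}\lesssim\frac1{\delta^2\ell_0}\int\mathbf e^*(y)\,\ell^{-1}\|\mathcal D\|^2_{L^2(\{|x-X(t,y)|<25\ell\})}\,dy\lesssim\ell_0^{-1}\|\mathcal D\|^2_{LE}.
\]
So the right side of \eqref{sum} is $O(\lambda^{2+\alpha+3\ep}\log\lambda\,\|f\|^2_{\cW_U})$. Since $2+\alpha=2(s_*-1)$, this proves \eqref{lossy}. Proposition \ref{boot} and Theorem \ref{thm1} are proved.\qed

\section{Proof of Theorem \ref{thm2}}\label{sec6}
Throughout this section $(s,\sigma)$ is as in Theorem \ref{thm2}. The letters $b,\ell,r,\tau$ receive new meanings.

\subsection{Reduction to norm inflation}
We start with the relative entropy inequality of \cite{Da,DP}.

\begin{lemma}\label{stability}
There are a neighborhood $\cO_0$ of $0$ and a constant $C_*\ge1$ with the following property. Let $U$ be a solution and $U_a$ a smooth function on $[0,t_1]$, both with values in $\cO_0$, and let $t_1\le\eta$. Then
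\[
\|(U-U_a)(t_1)\|_{L^2(B(0,\eta))}\le C_*e^{C_*\|dU_a\|_{L^1L^\infty}}\Big(\|(U-U_a)(0)\|_{L^2(B(0,C_*\eta))}+\|L_{U_a}U_a\|_{L^1L^2}\Big).
\]
\end{lemma}
\begin{proof}
Let $\cO_0$ be a small ball in the coordinates of Lemma \ref{structure}(e). Put $\Xi=\Xi(U)$, $\Xi_a=\Xi(U_a)$ and
\[
S^\alpha=\cG^\alpha(\Xi_a)-\cG^\alpha(\Xi)-\nabla\cG^\alpha(\Xi)\cdot(\Xi_a-\Xi).
\]
Then $S^0\simeq|U-U_a|^2$ and $|(S^1,S^2,S^3)|\le C_1S^0$. The chain rule applies, because $U$ is bounded and $dU\in L^\infty L^2$. Since $U$ is a solution,
\[
\partial_\alpha S^\alpha=\big(\nabla\cG^\alpha(\Xi_a)-\nabla\cG^\alpha(\Xi)\big)\cdot\partial_\alpha\Xi_a=(\Xi_a-\Xi)\cdot\partial_\alpha\big(\nabla\cG^\alpha(\Xi_a)\big)+O(|dU_a|S^0).
\]
Moreover, $|\partial_\alpha(\nabla\cG^\alpha(\Xi_a))|\lesssim|L_{U_a}U_a|$. Integrate over $|x|\le\eta+C_1(t_1-t)$ and use Gronwall's inequality.
\end{proof}

\begin{proposition}\label{block}
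For every $\eta\in(0,1)$ there is $U_0\in C_c^\infty(B(0,\eta))$ with $\|U_0\|_{s,\sigma}\le\eta$ and the following property. Every solution on $[0,\eta]$ with values in $\cO_0$, whose data equal $U_0$ on $B(0,C_*\eta)$, satisfies
\[
\sup_t\|h(t)\|_{H^s}\ge\eta^{-1}\quad\text{if }\sigma>\tfrac32,\qquad\qquad\sup_t\|\omega(t)\|_{H^\sigma}\ge\eta^{-1}\quad\text{if }\sigma\le\tfrac32 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm2} by using Proposition \ref{block}]
Let $\eta$ be small and $\eta_n=2^{-n}\eta$ for $n\ge1$. Choose disjoint balls $B(x_n,C_*\eta_n)$ in a bounded set. Let $U_0$ be the sum of the data given by Proposition \ref{block} for $\eta_n$, translated to $x_n$. Then $\|U_0\|_{s,\sigma}\le\eta$. A solution with these data takes values in $\cO_0$ for a short time, so Proposition \ref{block} applies to it for all large $n$. By continuity in $L^2$ and weak lower semicontinuity, a Sobolev bound for almost every $t$ would hold for every $t$. Hence the norm in Proposition \ref{block} is not essentially bounded.
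\end{proof}

From now on $\eta$ is fixed, and $\chi_\eta\in C_c^\infty(B(0,\eta))$ takes values in $[0,1]$ and equals $1$ on $B(0,\eta/2)$. In Sections \ref{sec62}--\ref{sec64} we assume that $\sigma>\frac32$, so that
\begin{equation}\label{srange}
\tfrac32<s<s_*(\sigma)<\tfrac{29}{14}.
\end{equation}

\subsection{The profile equation}\label{sec62}
Profiles are functions of $(\theta,y)\in\R\times\R^2$. Let $\mathcal S_0$ be the space of real Schwartz profiles whose Fourier transform in $\theta$ is supported in a given compact subset of $\R\setminus\{0\}$. On $\mathcal S_0$ consider
\[
\mathsf H=\tfrac12\big(\partial_\theta^{-1}\Delta_y+|y|^2\partial_\theta\big).
\]
At frequency $k$ in $\theta$, and in the variable $|k|^{1/2}y$, this is $i\operatorname{sgn}k$ times the two-dimensional harmonic oscillator, whose spectrum is $\{1,2,\dots\}$. So $E(\varphi)=e^{-\varphi\mathsf H}$ is a $2\pi$-periodic group that acts smoothly on $\mathcal S_0$ and preserves the $L^2$ norm.

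Let $\rho(\varphi)>0$ be $C^\infty$, even and $2\pi$-periodic, with mean value $1$. Define $\tau=\int_0^\varphi\rho^2$. We regard $\varphi$ and $\rho$ as functions of $\tau$, and write $'$ for $d/d\tau$. Then $\rho$ is periodic in $\tau$, and $\rho'(0)=0$. Put
\[
q=\rho^{-4}-\frac{\rho''}\rho,\qquad(\cL_\tau F)(\theta,y)=\frac1\rho F\Big(\theta+\frac{\rho'}{2\rho}|y|^2,\frac y\rho\Big).
\]
This is the lens transform (see for instance \cite{Ca}), applied at all frequencies $k$ at once. The operator $\cL_\tau$ preserves $\mathcal S_0$ and the $L^2$ norm. Both $\cL_\tau$ and $E(\varphi)$ commute with Fourier multipliers in $\theta$.

\begin{lemma}\label{lens}
Let $W\in C^\infty([0,z_1];\mathcal S_0)$ and $f(\tau,z)=\cL_\tau E(\varphi)W(z)$. Then $f$ and its derivatives in $(\tau,z)$ are bounded in the Schwartz space, and
\begin{gather}
\partial_\tau f+\tfrac12\partial_\theta^{-1}\Delta_yf+\tfrac12q(\tau)|y|^2\partial_\theta f=0,\label{paraxial}\\
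\partial_zf+\rho f\partial_\theta f=\cL_\tau\big(E\partial_zW+(EW)\,\partial_\theta(EW)\big).\label{nonlinear}
\end{gather}
\end{lemma}
\begin{proof}
The bounds follow from periodicity in $\tau$, and \eqref{nonlinear} is immediate. For $F=F(\varphi,\theta,y)$, the chain rule gives
\[
\Big(\partial_\tau+\tfrac12\partial_\theta^{-1}\Delta_y-\frac{\rho''}{2\rho}|y|^2\partial_\theta\Big)\cL_\tau F=\rho^{-2}\cL_\tau\big(\partial_\varphi+\tfrac12\partial_\theta^{-1}\Delta_y\big)F .
\]
Also, $\rho^{-4}|y|^2\cL_\tau F=\rho^{-2}\cL_\tau(|y|^2F)$. So the left side of \eqref{paraxial} equals $\rho^{-2}\cL_\tau(\partial_\varphi+\mathsf H)EW=0$.
\end{proof}
We will need the continuous functions
\[
G_1(\varphi,z)=\|\partial_\theta EW\|_{L^\infty},\qquad G_2(\varphi,z)=\|E\partial_zW+(EW)\,\partial_\theta(EW)\|_{L^2}.
\]

\subsection{The approximate solution}
Let $\bar c=c_s(0)$. By \eqref{REE}, $A^j(0)\partial_j(h,v)=(\bar c^2\dv v,\nabla h)$. The matrix $\mathsf N=A^3(0)-\bar c$ has kernel spanned by $\br=(\bar c,e_3)$. Its range is the kernel of $\bl=\frac12(\bar c^{-1},e_3)$, and $\bl\cdot\br=1$. When $v$ is parallel to $e_3$, Lemma \ref{structure}(b) gives $\tau_+(U,e_3)=(V^3+c_s)/(1+V^3c_s)$. Let $A'[\,\cdot\,]$ be the differential of $A^3$ at $0$. By first order perturbation theory for a simple eigenvalue,
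\begin{equation}\label{Gammas}
\Gamma_0:=\bl\cdot A'[(0,e_3)]\br=1-\bar c^2>0,\qquad\Gamma:=\bl\cdot A'[\br]\br=1-\bar c^2+\bar c\,\frac{dc_s}{dh}(0)>0 .
\end{equation}

Fix $W$, $\rho$ and a constant $a_0>0$, and let $\lambda\to\infty$. Implicit constants may depend on everything that has been fixed. Set
\[
b=\frac{\log\lambda}\lambda,\qquad r=\frac{a_0\lambda^{3/2-s}}{\log\lambda},\qquad\kappa=\frac1{\lambda r},\qquad\ell=\lambda r^2,\qquad\cA=b\lambda^{-1/2}r=a_0\lambda^{-s}.
\]
Up to constants and powers of $\log\lambda$, we have
\[
\kappa=\lambda^{s-5/2},\qquad\lambda\kappa^3=\lambda^{3s-13/2},\qquad\lambda^{5/2}\kappa^6=\lambda^{6s-25/2},\qquad\kappa^2r^{-\sigma}=\lambda^{(s-3/2)(\sigma+2)-2}.
\]
All four exponents are negative, by \eqref{srange} and $\frac{29}{14}<\frac{25}{12}$. So we can take $R$ to be a small positive power of $\lambda$ such that
\begin{equation}\label{smallness}
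R^{20}\big(\lambda\kappa^3+\lambda b\kappa+\lambda b^2+\lambda^{5/2}\kappa^6+\kappa^2r^{-\sigma}+r\big)\to0 .
\end{equation}
Profiles are evaluated at
\[
\theta=\lambda(x_3-\bar ct),\qquad y=\frac{(x_1,x_2)}r,\qquad\tau=\frac{\bar ct}\ell,\qquad z=\Gamma b\lambda\int_0^t\frac{dt'}{\rho},
\]
where $\rho$ in the integral is taken at $\tau=\bar ct'/\ell$. Thus $\|bF\|_{L^2_x}=\cA\|F\|_{L^2_{\theta,y}}$. Let $t_1$ be the time at which $z=z_1$. Then $t_1\to0$, and we may use $z$ as a time variable on $[0,t_1]$.

\begin{proposition}\label{approx}
There are a divergence-free field $J\in C_c^\infty(B(0,\eta))$ and a smooth function $U_a$ on $[0,t_1]$ such that
\begin{gather}
\|J\|_{H^{\sigma+1}}+\|U_a\|_{L^\infty L^\infty}=o(1),\qquad\|U_a-(0,J)-bf\br\|_{L^\infty L^2}=o(\cA),\label{A1}\\
\|dU_a\|_{L^1L^\infty}\le C\int_0^{z_1}G_1\,dz+o(1),\qquad\|L_{U_a}U_a\|_{L^1L^2}\le C\cA\int_0^{z_1}G_2\,dz+o(\cA).\label{A2}
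\end{gather}
In the integrals, $\varphi$ is regarded as a function of $z$. The constant $C$ depends only on the equation of state.
\end{proposition}
\begin{proof}
\emph{Step 1: The jet.} Suppose first that $s\ge2$, so that $r\ll\ell\to0$. Put
\[
\Psi(x)=\frac{\bar c\,\kappa^2r}{8\Gamma_0}\,\chi_\eta(x)\,\chi(y/R,0)\,q(x_3/\ell)\,|y|^2y\in\R^2,\qquad J=(-\partial_3\Psi,\ \partial_1\Psi_1+\partial_2\Psi_2).
\]
Then $\dv J=0$, and the support of $J$ has measure $O(R^2r^2)$. A derivative in $x_1$ or $x_2$ costs $r^{-1}=\lambda\kappa$, and a derivative in $x_3$ costs $\ell^{-1}=\lambda\kappa^2$. Therefore
\begin{equation}\label{jet}
|J_3|\lesssim R^3\kappa^2,\quad|J_1|+|J_2|\lesssim R^3\kappa^3,\quad|\nabla J|\lesssim R^3\lambda\kappa^3,\quad\|J\|_{H^{\sigma+1}}\lesssim R^4\kappa^2r^{-\sigma}.
\end{equation}
For the stationary function $U_J=(0,J)$, the left sides of \eqref{REE} are $O(|J\cdot\nabla J|)$. Since $\cA\ge\lambda^{-3/2}r$, \eqref{smallness} gives
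\begin{equation}\label{jeterror}
\|L_{U_J}U_J\|_{L^2}\lesssim\|J\cdot\nabla J\|_{L^2}\lesssim R^7\lambda\kappa^6r=o(\cA).
\end{equation}
For $|\theta|,|y|\le R$ and $t\le t_1$, both cutoffs equal $1$ and $x_3/\ell=\tau+\kappa^2\theta$. In this region,
\begin{equation}\label{jetcore}
J_3=\kappa^2J_*+O(R^3\kappa^4),\qquad J_*=\frac{\bar c}{2\Gamma_0}\,q(\tau)|y|^2 .
\end{equation}
If $s<2$, we take $J=0$. In that case $\lambda\kappa^2\to0$.

\emph{Step 2: The sound pulse.} We use the expansion that leads to the Khokhlov--Zabolotskaya equation \cite{ZK}, now with the jet as a potential. Put
\[
U_a=U_J+U_w,\qquad U_w=b\big(f\br+\kappa U_1+\kappa^2U_2+bU_3\big).
\]
The correctors are chosen so that
\begin{align}
\mathsf N\partial_\theta U_1+\textstyle\sum_{j\le2}A^j(0)\br\,\partial_{y_j}f&=0,\label{U1}\\
\mathsf N\partial_\theta U_2+\bar c\,\br\,\partial_\tau f+\textstyle\sum_{j\le2}A^j(0)\partial_{y_j}U_1+J_*A'[(0,e_3)]\br\,\partial_\theta f&=0,\label{U2}\\
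\mathsf N\partial_\theta U_3+A'[\br]\br\,f\partial_\theta f&=\Gamma\br\,f\partial_\theta f.\label{U3}
\end{align}
Equation \eqref{U1} is solved by $U_1=(0,\partial_\theta^{-1}\nabla_yf,0)$. With this choice, $\bl$ applied to the last three terms of \eqref{U2} gives $\bar c$ times the left side of \eqref{paraxial}. So \eqref{U2} has a solution with components in $\mathcal S_0$. By \eqref{Gammas}, equation \eqref{U3} is solved by $f^2$ times a constant vector. The correctors and their derivatives are bounded in the Schwartz space. Together with \eqref{jet} and \eqref{smallness}, this proves \eqref{A1}.

On profiles, $\partial_3=\lambda\partial_\theta$, $\partial_j=\lambda\kappa\partial_{y_j}$ for $j\le2$, and
\[
\partial_t=-\bar c\lambda\partial_\theta+\bar c\lambda\kappa^2\partial_\tau+\dot z\,\partial_z,\qquad\dot z=\Gamma b\lambda/\rho .
\]
Hence $\|dU_a\|_{L^\infty}\le Cb\lambda\|\partial_\theta f\|_{L^\infty}+o(1)=C\Gamma^{-1}\dot z\,G_1+o(1)$. This is the first bound in \eqref{A2}.

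\emph{Step 3: The error.} We have
\[
L_{U_a}U_a=L_{U_J}U_J+\big(A^j(U_a)-A^j(U_J)\big)\partial_jU_J+L_{U_a}U_w .
\]
The first two terms are $o(\cA)$ in $L^2$, by \eqref{jeterror} and \eqref{jet}. In the third term, expand $A^j$ to first order at $0$ and replace $J$ by $\kappa^2J_*e_3$. The terms of orders $b\lambda$, $b\lambda\kappa$ and $b\lambda\kappa^2$ cancel by $\mathsf N\br=0$, \eqref{U1} and \eqref{U2}. By \eqref{U3}, the terms of order $b^2\lambda$ add up to
\[
b\dot z\,\big(\partial_zf+\rho f\partial_\theta f\big)\br .
\]
By \eqref{nonlinear}, this has $L^2$ norm $|\br|\cA\,\dot z\,G_2$.

For $s\ge2$, every remaining term is bounded by $b\lambda(\kappa^3+b\kappa+b^2)R^6$ times a rapidly decaying function of $(\theta,y)$. This includes the error made in replacing $J$. Indeed, for $|\theta|,|y|\le R$ we use \eqref{jet} and \eqref{jetcore}, and outside this region the profiles gain every power of $R^{-1}$. For $s<2$, the replacement costs an additional $O(\lambda\kappa^2\cA)$ in $L^2$. By \eqref{smallness}, all these terms are $o(\cA)$ in $L^2$, uniformly in $t$. This proves \eqref{A2}.
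\end{proof}

\subsection{Proof of Proposition \ref{block} for $\sigma>\frac32$}\label{sec64}
\emph{Step 1: The Burgers profile.} Let $\Phi=\Phi_1(\theta)\chi_1(y,0)$, where $0\ne\Phi_1\in C_c^\infty(\R)$ is real. Fix $a_0$ so that
\begin{equation}\label{a0}
a_0|\br|\,\big\||D_\theta|^s\partial_\theta\Phi\big\|_{L^2}\le\eta/2 .
\end{equation}
Let $W^0$ solve $\partial_zW^0+W^0\partial_\theta W^0=0$ with $W^0(0)=\partial_\theta\Phi$. It is $C^\infty$ and compactly supported for $z<z_*=1/\max(-\Phi_1'')$. For $|y|\le2$ it does not depend on $y$, and $\sup_\theta|\partial_\theta W^0|\to\infty$ as $z\to z_*$. Since $s>\frac32$, the Sobolev inequality in $\theta$ shows that $\||D_\theta|^sW^0(z)\|_{L^2}\to\infty$.

Let $C_\eta$ be the norm of multiplication by $\chi_\eta$ on $H^s$. Choose $z_1<z_*$ and then $N$ such that the multiplier $\mathsf M=\min(|D_\theta|,N)^s$ satisfies
\begin{equation}\label{big}
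a_0\bar c\,\|\mathsf MW^0(z_1)\|_{L^2}\ge2C_\eta/\eta .
\end{equation}

\emph{Step 2: Choice of $W$ and $\rho$.} Let $\iota\in(0,1)$, and put $I=\int_0^{z_1}\|\partial_\theta W^0\|_{L^\infty}dz$. Let $W$ be obtained from $W^0$ by a smooth even cutoff to $n^{-1}\le|D_\theta|\le n$. As $n\to\infty$, $W\to W^0$ in $C^1([0,z_1];H^3)$. Since $E(0)$ is the identity, we can fix $n$ so that
\[
\sup_z\|W-W^0\|_{L^2}<\iota,\qquad\int_0^{z_1}G_1(0,z)\,dz<I+1,\qquad\int_0^{z_1}G_2(0,z)\,dz<\iota .
\]
Next, fix $\rho$ so concentrated near $2\pi\mathbb Z$ that the last two inequalities also hold with $G_i(0,z)$ replaced by
\[
\overline G_i(z)=\frac1{2\pi}\int_0^{2\pi}G_i(\varphi,z)\rho(\varphi)\,d\varphi .
\]
Along the approximate solution, $dz=\Gamma\bar c^{-1}b\lambda\ell\,\rho\,d\varphi$, and $b\lambda\ell=a_0^2\lambda^{4-2s}/\log\lambda$. If $s\ge2$, a period in $\varphi$ corresponds to a $z$-interval whose length tends to $0$. So the integrals in \eqref{A2} converge to $\int\overline G_i\,dz$. If $s<2$, then $\varphi\to0$ uniformly on $[0,t_1]$, and they converge to $\int G_i(0,z)\,dz$. In both cases, for large $\lambda$,
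\begin{equation}\label{final}
\|dU_a\|_{L^1L^\infty}\le C(I+1),\qquad\|L_{U_a}U_a\|_{L^1L^2}\le C\iota\cA .
\end{equation}

\emph{Step 3: The data.} Let $\Phi_0=\cL_0\Phi$, and put
\[
U_0=(0,J)+b\big(\partial_\theta\Phi_0\,\br+\kappa(0,\nabla_y\Phi_0,0)\big)\big|_{t=0}.
\]
For large $\lambda$ this belongs to $C_c^\infty(B(0,\eta))$. Its velocity is $J+b\lambda^{-1}\nabla_x\Phi_0$, so its vorticity is $\curl J$. The $H^s$ norm of the second summand converges to the left side of \eqref{a0}. Since $s\le\sigma+1$, \eqref{A1} gives $\|U_0\|_{s,\sigma}\le\eta$ for large $\lambda$. It also gives $\|U_0-U_a(0)\|_{L^2}\le C\iota\cA$.

\emph{Step 4: Norm inflation.} Let $U$ be a solution as in Proposition \ref{block}. At time $t_1$ the pulse is concentrated near $x=\bar ct_1e_3\to0$, so $\|(1-\chi_\eta)bf\|_{L^2}=o(\cA)$. Lemma \ref{stability}, \eqref{A1} and \eqref{final} give, for large $\lambda$,
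\[
\|\chi_\eta h(t_1)-\bar c\,bf|_{t=t_1}\|_{L^2}\le C_I\,\iota\cA .
\]
Here $C_I$ depends only on $I$ and on the equation of state. In particular, it does not depend on $\iota$, $n$, $\rho$, $\lambda$ or $U$. Apply $\min(|D_3|/\lambda,N)^s$, which acts on profiles as $\mathsf M$ and has norm $N^s$. Since $\|\mathsf Mf\|_{L^2}=\|\mathsf MW\|_{L^2}$ and $\lambda^s\cA=a_0$, we get
\[
C_\eta\|h(t_1)\|_{H^s}\ge\|\chi_\eta h(t_1)\|_{H^s}\ge a_0\bar c\,\|\mathsf MW^0(z_1)\|_{L^2}-a_0N^s(\bar c+C_I)\iota .
\]
The numbers $a_0$, $N$ and $I$ were fixed before $\iota$. So we may take $\iota$ so small that the last term is at most $C_\eta/\eta$. By \eqref{big}, $\|h(t_1)\|_{H^s}\ge\eta^{-1}$.\qed

\subsection{Proof of Proposition \ref{block} for $\sigma\le\frac32$}
By \eqref{strip}, $\frac12<\sigma\le\frac32$. We use norm inflation for the incompressible Euler equations in $\R^3$.

\begin{theorem}[\cite{Luo,BL}]\label{incompressible}
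Let $0<j\le\frac52$ and $\iota>0$. There are $t_*\le\iota$ and a smooth finite energy solution $(\mathsf v,\mathsf p)$ of the incompressible Euler equations on $[0,t_*]$ with $\|\mathsf v(0)\|_{H^j}\le\iota$ and $\|\mathsf v(t_*)\|_{\dot H^j}\ge\iota^{-1}$.
\end{theorem}

For $j<\frac52$ this is \cite[Theorem 1.1]{Luo}. For $j=\frac52$, Bourgain and Li \cite{BL} construct arbitrarily small $H^{5/2}$ data with a solution whose vorticity is bounded in $L^1\cap L^\infty$ but is not in $L^\infty([0,t_0];\dot H^{3/2})$ for any $t_0>0$; see also \cite{KJ}. This implies the form above. Indeed, if it failed for some $\iota$, the logarithmic Sobolev inequality would show that all smooth solutions with $\|\mathsf v(0)\|_{H^{5/2}}\le\iota$ exist on $[0,\iota]$, with a uniform $H^{5/2}$ bound. Mollifying the data of \cite{BL} would then produce a solution in $L^\infty H^{5/2}$. By Yudovich's uniqueness argument, it would be the solution of \cite{BL}, which is a contradiction.

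Apply Theorem \ref{incompressible} with $j=\sigma+1$ and $\iota=\eta/4$. Let $r\to0$, and put $b=r^{\sigma-1/2}\to0$ and $t_1=rt_*/b\le\eta$. Define
\[
U_a(t,x)=(b^2\mathsf p,\ b\mathsf v)\Big(\frac{bt}r,\frac xr\Big),\qquad U_0=\big(0,\ \chi_\eta\,b\,\mathsf v(0,\cdot/r)\big).
\]
By scaling, $\|U_0\|_{s,\sigma}\le2\|\chi_\eta(r\,\cdot)\mathsf v(0)\|_{H^{\sigma+1}}\le\eta$ for small $r$.

Insert $U_a$ in \eqref{REE}. The terms of orders $b/r$ and $b^2/r$ vanish by the incompressible equations, and the others are $O(b^3/r)$. Hence
\[
\|dU_a\|_{L^1L^\infty}=O(1),\qquad\|L_{U_a}U_a\|_{L^1L^2}+\|U_0-U_a(0)\|_{L^2}=o(br^{3/2}).
\]
Let $U$ be a solution as in Proposition \ref{block}, and put $\tilde v=b^{-1}v(t_1,r\,\cdot)$. By Lemma \ref{stability}, $\tilde v\to\mathsf v(t_*)$ in $L^2_{\rm loc}$, uniformly over all such solutions. Also, $\|\omega(t_1)\|_{\dot H^\sigma}=\|\curl\tilde v\|_{\dot H^\sigma}$. The $\dot H^\sigma$ seminorm is lower semicontinuous under convergence in distributions, and $\|\curl\mathsf v(t_*)\|_{\dot H^\sigma}\ge4/\eta$. So $\|\omega(t_1)\|_{H^\sigma}\ge\eta^{-1}$ for small $r$. This completes the proofs of Proposition \ref{block} and Theorem \ref{thm2}.\qed

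\section{Appendix}
\subsection{Proof of Lemma \ref{structure}}
Part (a) is classical; see \cite{CB}, and \cite{Z} for the passage from \eqref{cons} to \eqref{REE}.

For (b), let $\zeta=(-\tau,\xi)$. A variation $(\dot h,\dot u)$ with $u\cdot\dot u=0$ is an eigenvector with eigenvalue $\tau$ exactly when
\[
(u\cdot\zeta)\dot h+c_s^2\,\zeta\cdot\dot u=0,\qquad(u\cdot\zeta)\dot u+\big(\zeta+(u\cdot\zeta)u\big)\dot h=0,
\]
where the products are taken in the Minkowski metric. If $u\cdot\zeta=0$, that is, $\tau=V\cdot\xi$, these equations say that $\dot h=0$ and $\zeta\cdot\dot u=0$. This defines a two-dimensional space.

If $u\cdot\zeta\ne0$, then $\dot h\ne0$, and the variation of $e^hu$ is $-e^h\dot h\,\zeta/(u\cdot\zeta)$. So the variation of $v$ is parallel to $\xi$. The first equation becomes $g^{\alpha\beta}\zeta_\alpha\zeta_\beta=0$. This quadratic polynomial in $\tau$ is positive at $\tau=V\cdot\xi$ and negative at $\tau=\pm|\xi|$. This gives the order of the eigenvalues, and counting dimensions gives the formula for $E_+\oplus E_-$.

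For (c) and (d), let $\Omega_{\alpha\beta}=\partial_\alpha(e^hu_\beta)-\partial_\beta(e^hu_\alpha)$. The second equation in \eqref{REE} says that $u^\alpha\Omega_{\alpha\beta}=0$. Its spatial part is $\partial_tv+\nabla(e^hu^0)=V\times\omega$, and taking the curl gives (c). On the three-dimensional space of two-forms annihilated by $u$, both $\Omega\mapsto(\Omega_{ij})$ and $\Omega\mapsto\epsilon^{\alpha\beta\gamma\delta}u_\beta\Omega_{\gamma\delta}$ are injective. This gives (d).

For (e), we follow \cite{RS} and take $\Xi_\beta=e^{-h}u_\beta$ and $\cG^\alpha=p\,\Xi^\alpha$. From $e^{-2h}=-\Xi^\beta\Xi_\beta$ and $dp=(p+\varrho)dh$, we get
\[
\partial\cG^\alpha/\partial\Xi_\beta=(p+\varrho)u^\alpha u^\beta+p\,m^{\alpha\beta}.
\]
At $U=0$, $\nabla^2\cG^0=(p+\varrho)\operatorname{diag}(c_s^{-2},1,1,1)$.\qed

\subsection{The non-relativistic equations}\label{classical}
Consider the isentropic Euler equations with $p=\varrho^\gamma$, $\gamma>1$. Let $v$ be the velocity, and let $dh=dp/\varrho$, with $h=0$ at the background density. Put $U=(h,v)$, $V=v$ and $\cO=\{\varrho>0\}$. The equations are
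\begin{equation}\label{CE}
\bT h+c_s^2\dv v=0,\qquad\bT v+\nabla h=0 .
\end{equation}

\begin{corollary}
Theorems \ref{thm1} and \ref{thm2} hold for \eqref{CE}, with $g^{-1}=-\bT\otimes\bT+c_s^2\sum_j\partial_j\otimes\partial_j$.
\end{corollary}
\begin{proof}
We check each property of the system that was used. Parts (a)--(c) of Lemma \ref{structure} hold with $\tau_\pm=v\cdot\xi\pm c_s|\xi|$, with $E_\pm$ spanned by $(\pm c_s|\xi|,\xi)$, and with $E_0=\{\phi^0=0,\ \xi\cdot\mathring\phi=0\}$. The only exception is the bound $1$ for the speeds. It was used only in the proof of Theorem \ref{thm1}, on a compact set of states, where it can be arranged by changing the unit of time. Part (e) holds for the conservation of mass and momentum, with $\Xi=(h-\frac12|v|^2,v)$, $\cG^0=p$ and $\cG^j=pv^j$. Theorem \ref{zhang} for \eqref{CE} is the constant entropy case of the first main theorem of \cite{AZ}.

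In Section \ref{sec6}, the matrices $A^j(0)$ are unchanged, and \eqref{Gammas} holds with $\Gamma_0=1$ and $\Gamma=1+\bar c\,\frac{dc_s}{dh}(0)$. The error of $(0,J)$ is $(0,J\cdot\nabla J)$. The error of the rescaled incompressible solution is again $O(b^3/r)$.
\end{proof}

\end{document}
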